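\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{eg}[thm]{Example}
\newtheorem{setup}[thm]{Set-up}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\C}{\mathbf C}
\newcommand{\bH}{\mathbb H}\newcommand{\bV}{\mathbb V}\newcommand{\bE}{\mathbb E}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
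\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fu}{\mathfrak u}\newcommand{\fp}{\mathfrak p}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\cris}{\mathrm{cris}}\newcommand{\st}{\mathrm{st}}
\newcommand{\var}{\mathrm{var}}\newcommand{\fix}{\mathrm{fix}}
\newcommand{\bK}{\breve K}\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Frac}{Frac}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Zeros of the Bloch--Kato logarithm]{Zeros of the Bloch--Kato logarithm and specialization of Selmer groups}
\author{Claude}
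\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bV_p$ be a $p$-adic local system of negative weight coming from a smooth projective family over a curve $S$ over a number field. Assume that each irreducible constituent has infinite geometric monodromy and a tangent space of dimension at least two. For all large $p$, we prove that $H^1(S,\bV_p)$ injects into the Bloch--Kato Selmer group of the fibre at all but finitely many closed points of $S$, with no bound on their degree. At every point of large degree the map stays injective after localization at $p$. Both results come from a local theorem: the Bloch--Kato logarithm of a nonzero class has a finite and uniformly bounded number of zeros on $S(\overline{\Q}_p)$. The main step is a bound, independent of $p$, for the ramification of these zeros.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent\textbf{Selmer groups in one-parameter families.}
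Let $S$ be a smooth curve over a number field $F$, and let $\mathcal A\to S$ be an abelian scheme without isotrivial part. By a theorem of Silverman \cite{Sil83}, the map $\mathcal A(S)\to\mathcal A_x(F(x))$ fails to be injective for only finitely many closed points $x$ of any given degree. For elliptic curves there are infinitely many exceptions in total, as soon as there is a section of infinite order. In higher relative dimension the picture changes. Masser--Zannier \cite{MZ12,MZ20} and Barroero--Capuano \cite{BC20} proved that relations which impose at least two conditions hold at only finitely many points of $S(\overline F)$.

In the formalism of Bloch and Kato \cite{BK90}, the Mordell--Weil group of a general motive is replaced by a Selmer group, and the logarithm of an abelian variety is replaced by the inverse of an exponential map in local Galois cohomology. Two questions arise.
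\begin{enumerate}
\item Do independent cohomology classes on $S$ stay independent in the Selmer groups of all but finitely many fibres?
\item Is this independence already visible in the local conditions at $p$?
\end{enumerate}
For points of bounded degree, the first question is answered by the uniform open image theorem of Cadoret--Tamagawa \cite{CT13}. The methods that remove the degree bound for abelian schemes use heights and the algebraicity of the Jacobian, and neither is available for a Galois cohomology class. The second question is of Leopoldt type. It asks for the independence of $p$-adic regulators over $\Q_p$, and even for abelian schemes it does not follow from the results above.

We answer both questions for large $p$. Let $S/F$ be a smooth, affine, geometrically connected curve, let $f\colon X\to S$ be smooth and projective, and fix integers $i<2j$. Put
\[
\bH_p=R^if_*\Q_p(j),\qquad \cH=R^if_*\Omega^\bullet_{X/S}(j).
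\]
Let $\bV_p\subset\bH_p$ and $\cV\subset\cH$ be the direct summands cut out by a relative algebraic correspondence that acts as a projector. Fix an embedding $F\subset\C$. We call $\cV$ \emph{wide} if every nonzero flat subbundle $\cW\subset\cV_\C$ has infinite monodromy and satisfies
\[
\dim\ \cW_x/(\cW_x\cap\Fil^0)\geq2\qquad\text{for all }x\in S(\C).
\]
For example, if $\cV_\C$ is irreducible with infinite monodromy, this just says that the tangent space $\cV/\Fil^0$ has rank at least two. For a number field $E$, let $H^1_g(E,-)$ be the Bloch--Kato Selmer group of classes that are unramified almost everywhere and de Rham above $p$.

\begin{theoremA}[{\normalfont see Theorem~\ref{thm:global}}]
Assume that $\cV$ is wide. For every sufficiently large prime $p$, the following hold.
\begin{enumerate}
\item For all but finitely many closed points $x\in S$, specialization is an injection
\[
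H^1(S,\bV_p)\lhook\joinrel\longrightarrow H^1_g(F(x),\bV_{p,x}),\qquad\nu\longmapsto\nu(x).
\]
\item For every closed point $x$ of sufficiently large degree, the map
\[
H^1(S,\bV_p)\longrightarrow\bigoplus_{w\mid p}H^1_g(F(x)_w,\bV_{p,x})
\]
is injective.
\item If $\nu\neq0$, then $\loc_w\nu(x)\neq0$ at every place $w\mid p$ of $F(x)$, for all but finitely many $x$. The number of exceptions is bounded independently of $\nu$.
\end{enumerate}
\end{theoremA}

The classes $\nu$ are not assumed to be motivic. When they are, Theorem A implies the corresponding independence in Chow groups or higher Chow groups. The reverse deduction would require the injectivity of regulators, which is open. In Section~\ref{sec:global} we apply the theorem to abelian schemes, Eisenstein classes and Ceresa classes.

\medskip
\noindent\textbf{Zeros of the Bloch--Kato logarithm.}
Theorem A comes from a statement over one completion $K=F_v$, with $v\mid p$. For $\nu\in H^1(S_K,\bH_p)$, put
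\[
Z(\nu)=\{x\in S(\overline K):\ \nu(x)=0\text{ in }H^1(K(x),\bH_{p,x})\}.
\]
On a residue disc of good reduction this is the zero set of $x\mapsto\log_{\mathrm{BK}}\nu(x)$, an analytic section of $\cH/\Fil^0$. A single coordinate of this section typically has infinitely many zeros in the disc, as $\log(1+t)$ does. The \emph{width} of $\nu$ counts the independent conditions imposed by the vanishing of $\nu(x)$; see Definition~\ref{def:width}. If $\cV$ is wide, every nonzero class with values in $\bV_p$ has width at least two.

\begin{theoremB}[{\normalfont = Theorem~\ref{thm:local}(2)}]
For $p$ sufficiently large there is an integer $B$ such that $\#Z(\nu)\leq B$ for every $\nu\in H^1(S_K,\bH_p)$ of width at least two.
\end{theoremB}

Points of bad reduction are included. The passage to Theorem A is short. If $\nu(x)=0$, then all conjugates of $x$ lie in $Z(\nu)$. Hence $x$ has degree at most $B$, and \cite{CT13} applies.

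\medskip
\noindent\textbf{Local conditions over ramified fields.}
The starting point of this work was the paper of Du and Zhao \cite{DZ26}, which computes the Bloch--Kato local conditions over an arbitrarily ramified field from the Breuil--Kisin prism of that field. In Theorem B all ramified fields occur at once. A point $x$ determines an arc from the Breuil--Kisin disc of $K(x)$ to $S$, and the local condition at $x$ can be read off from one $F$-crystal on $S$, pulled back along this arc. The main difficulty is that these arcs vary without bound. We remove it as follows.

\begin{theoremC}[{\normalfont = Theorem~\ref{thm:local}(1)}]
There is a constant $C$, depending only on $f$, $i$ and $j$, with the following property. If $p$ is sufficiently large, $\nu\in H^1(S_K,\bH_p)$ has width at least two, and $x\in Z(\nu)$, then $K(x)/K$ has ramification index at most $C$.
\end{theoremC}

The proof compares two Gauss norms on the space of polynomials of degree at most $D$ in a horizontal section of the $F$-crystal. Frobenius shows that the logarithms of the two norms differ by $O(D)$ on average. On the other hand, a zero of $\nu$ imposes two conditions. This lets us find a subspace of half the dimension that vanishes to order about $D^2$ at $x$ and at all its conjugates. If $x$ is highly ramified, the two estimates are incompatible.

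Once the ramification is bounded, the Frobenius conjugates of a zero give a point on a fixed affinoid space. An Ax--Schanuel inequality then shows that only finitely many residue discs contain zeros.

\begin{rem}
The bound two on the width is sharp, by the example of elliptic schemes. The degree condition in Theorem A(2) is also needed, since at points of small degree the target can have smaller dimension than the source. We do not treat small primes, bases of higher dimension, or classes with values in the isotrivial part of $\bH_p$. The finite set in Theorem A(1) is not effective. We make no claim about torsion values of complex normal functions.
\end{rem}

\noindent\textbf{Some related works.}
For abelian schemes, the relative Manin--Mumford conjecture is a theorem of Gao--Habegger \cite{GH23}. For normal functions of higher level, Gao--Zhang \cite{GZ26} and Kerr--Tayou \cite{KT24} control the positive-dimensional part of the torsion locus. Finiteness of the non-special isolated points is recorded as an expectation in \cite{KT24}, and Theorem A is a Galois-theoretic form of it over a curve. Certain families of Ceresa cycles are handled in \cite{BDDS26} by reduction to abelian schemes.

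The division into a ramified and an unramified step goes back to the work of Raynaud \cite{Ray83}, Coleman \cite{Col87} and Buium \cite{Bui96} on torsion points of curves. Dogra \cite{Dog25}, Dogra--Pandit \cite{DP26} and Dogra--Saha \cite{DS26} have carried it to Zilber--Pink problems in a constant torus or abelian variety. Theorem C is an analogue of Coleman's ramification theorem for a varying motive of any negative weight, and the affinoid in Section~\ref{sec:discs} is the generic fibre of one of Buium's jet spaces. For varying abelian varieties and points over a fixed $p$-adic field, see Lawrence--Zannier \cite{LZ20} and Dogra \cite{Dog22}. The latter already combines $p$-adic integrals with the Ax--Schanuel theorem of \cite{BCFN}, a special case of which we reprove in Appendix~\ref{app}. Our auxiliary functions are in the tradition of Siegel's method (compare \cite{Bom81}), and Lemma~\ref{lem:cyclic} is modelled on Katz's cyclic vector \cite{Kat87b}. No theorem of \cite{DZ26} is used in the proofs.

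\section{Notation}

\begin{notn}
The words ``$p$ is large'' mean that $p$ exceeds a bound depending only on objects defined over $F$. We increase this bound finitely many times. In particular, $K=F_v$ is unramified over $\Q_p$. Let $q$ be the cardinality of its residue field. Put $W=W(\overline{\mathbf F}_p)$ and $\bK=W[1/p]$.

Let $\cR\subset\bK[[t]]$ be the ring of series converging on the open unit disc. Let $\phi$ be its Frobenius-semilinear endomorphism with $\phi(t)=t^p$. For $\ep>0$, put
\[
\Big|\sum a_nt^n\Big|_\ep=\max_n|a_n|p^{-n\ep}.
\]
This multiplicative norm extends to $\Frac\cR$, and
\begin{equation}\label{eq:gauss}
|dh/dt|_\ep\leq p^\ep|h|_\ep,\qquad|\phi(h)|_{\ep/p}=|h|_\ep.
\end{equation}
If $h\in\cR$ has at least $n$ zeros in $|t|\leq p^{-\ep}$, counted with multiplicity, then its Newton polygon gives
\begin{equation}\label{eq:schwarz}
|h|_{\ep/p}\geq p^{n\ep(1-1/p)}|h|_\ep\geq p^{n\ep/2}|h|_\ep.
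\end{equation}
For a finite free $W[[t]]$-module $L$, we also write $|\cdot|_\ep$ for the maximum norm on $L\otimes\cR$ in any basis of $L$.
\end{notn}

\begin{notn}\label{notn:vol}
Let $M$ be a finite-dimensional $\bK$-vector space with ultrametric norms $\|\cdot\|$ and $\|\cdot\|'$. Each induces a norm on $\det M$. Let $\vol(\|\cdot\|',\|\cdot\|)$ be the logarithm to base $p$ of the ratio of the induced norms. The following facts follow from the existence of orthogonal bases adapted to a subspace.
\begin{enumerate}
\item $\vol$ is additive in short exact sequences, for the induced and quotient norms.
\item If $\|\cdot\|'\geq p^\lambda\|\cdot\|$, then $\vol(\|\cdot\|',\|\cdot\|)\geq\lambda\dim M$.
\item If $\varphi$ is a Frobenius-semilinear bijection of $M$, then $\vol(\|\varphi(\cdot)\|,\|\cdot\|)=\log_p|\det\varphi|$.
\end{enumerate}
\end{notn}

A \emph{subconnection} is a subbundle stable under the connection. Differential Galois groups commute with extension of the field of constants \cite[\S1.3]{Kat87a}. All our connections are regular singular, so over $\C$ these groups are the Zariski closures of the monodromy groups.

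\section{The universal extension and its $F$-crystal}

We construct one geometric local system whose invariant vectors detect the vanishing of all the classes $\nu(x)$. We then express this vanishing in terms of horizontal sections.

\subsection{The width of a class}

By Deligne \cite[\S4.2]{Del71}, the connection $\cH$ is semisimple and the identity component of its Galois group is semisimple. Write
\[
\cH=\cH^\fix\oplus\cH^\var,
\]
where $\cH^\fix$ is the largest subconnection with finite monodromy. This decomposition respects the Hodge filtration, and $\bH_p$ decomposes in the same way.

Let $\alpha\in H^1_\dR(S_{K},\cH)$. By semisimplicity there is a smallest subconnection $\cH_\alpha\subset\cH^\var_K$ such that $\alpha^\var$ comes from $H^1_\dR(S_K,\cH_\alpha)$.

A class $\nu\in H^1(S_K,\bH_p)$ has a $G_K$-invariant image $\bar\nu$ in
\[
H^1(S_{\overline K},\bH_p)=\ker\big(H^{i+1}(X_{\overline K},\Q_p(j))\to H^{i+1}(X_{\bar x},\Q_p(j))\big),
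\]
where $\bar x$ is any geometric point. The de Rham comparison theorem for the variety $X_K$ turns $\bar\nu$ into a class $\nu_\dR\in H^1_\dR(S_K,\cH)$. We use the comparison isomorphisms of \cite{Bei13}. They are functorial and multiplicative, and they commute with algebraic correspondences \cite{DN18}.

\begin{defn}\label{def:width}
The \emph{width} of $\nu$ is the minimum, over $x\in S(\overline K)$, of the dimension of the image of $\cH_{\nu_\dR,x}$ in $\cH_x/\Fil^0$.
\end{defn}

\begin{lem}\label{lem:width}
\textup{(1)} The width does not decrease under a finite extension of $K$, or under pullback along a dominant morphism of smooth affine curves.

\textup{(2)} If $\cV$ is wide, then $H^1(S,\bV_p)\to H^1(S_K,\bV_p)$ is injective, and every nonzero element of the target has width at least two.
\end{lem}

\begin{proof}
(1) We claim that $\cH_\alpha$ commutes with pullback. It suffices to treat a morphism that is generically Galois. The minimal subconnection upstairs is Galois-stable, so it descends. It carries $\alpha^\var$, because pullback is injective on $H^1_\dR$ with any coefficients. This proves the claim.

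(2) The sheaf $\bV_p$ has no geometric invariants, so both groups inject into $H^1(S_{\overline K},\bV_p)$. If $\nu\neq0$, then $\nu_\dR$ is therefore a nonzero class with values in $\cV\subset\cH^\var$. Hence $\cH_{\nu_\dR}$ is a nonzero subconnection of $\cV_K$. Now choose an $F$-isomorphism $\overline K\simeq\C$.
\end{proof}

\subsection{Deformation to the normal cone}

Replace $S$ by a finite \'etale cover, so that the Galois group of $\cH$ is connected. Then the fixed part is the image of $H^i(X)$.

Let $\Gamma\subset X\times S$ be the graph of $f$, and let $h$ be the canonical section of $\cO(\Gamma)$. Inside the product of the total space of $\cO(\Gamma)$ with $\mathbf A^1$, put
\[
Y=\{(u,\tau):u\tau=h\},\qquad g\colon Y\longrightarrow S.
\]
The morphism $g$ is smooth, and $Y_x$ is the deformation of $X$ to the normal bundle of $X_x$. The open set $\tau\neq0$ is the constant family $Y^\circ\times S$, with $Y^\circ=X\times\mathbf G_m$. The smooth divisor $\tau=0$ is a line bundle over $\Gamma\simeq X$. The Gysin sequence of a geometric fibre therefore reads
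\begin{multline*}
H^{i+1}(Y^\circ)(j+1)\to H^i(X_x)(j)\to H^{i+2}(Y_x)(j+1)\\
\to H^{i+2}(Y^\circ)(j+1)\to H^{i+1}(X_x)(j).
\end{multline*}
Let $[\tau]\in H^1(\mathbf G_m)(1)$ be the Kummer class. The residue maps kill the classes coming from $X$, and send $\alpha\cup[\tau]$ to $\pm\alpha|_{X_x}$. So the first arrow has the fixed part as its image. Put $\bE=R^{i+2}g_*\Q_p(j+1)$, and let $\cE$ be its de Rham counterpart. We obtain exact sequences
\begin{equation}\label{eq:ext}
0\to\bH_p^\var\to\bE\to A_p\to0,\qquad0\to\cH^\var\to\cE\to A_\dR\otimes\cO_S\to0.
\end{equation}
Here $A_p$ and $A_\dR$ are subspaces of the cohomology of $Y^\circ$. The second sequence is strict for the Hodge filtrations. Write $\delta$ for the connecting maps.

\begin{lem}\label{lem:boundary}
For $\nu\in H^1(S_K,\bH_p)$, put $a_\nu=\bar\nu\cup[\tau]\in A_p^{G_K}$ and $a_{\nu,\dR}=\nu_\dR\cup[d\tau/\tau]$. Then
\[
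\delta(a_\nu)=\pm\nu^\var,\qquad\delta(a_{\nu,\dR})=\pm\nu_\dR^\var.
\]
The first identity also holds over $F$. In particular, if $\nu(x)=0$, then $a_\nu$ lifts to a Galois-invariant vector of $\bE_x$.
\end{lem}

\begin{proof}
By the Gysin triangle on $S$, the geometric class $\delta(a)$ is, up to sign, the image in $H^1(S_{\overline K},\bH_p^\var)$ of the residue of $a$ along the divisor $\tau=0$ of the total space $Y$; see \cite[Lemma~9.5]{Jan90}. For $a=\alpha\cup[\tau]$ this residue is $\pm\alpha\in H^{i+1}(X)$. The same holds in Betti cohomology, hence in de Rham cohomology. Finally, $\bH_p^\var$ has no geometric invariants, so an arithmetic class with these coefficients is determined by its geometric class.
\end{proof}

If $\cV$ is wide and $\nu\in H^1(S,\bV_p)$, the lemma shows that, over a finite extension of $F(x)$, the extension defined by $\nu(x)$ is a subquotient of the cohomology of a variety. Thus $\nu(x)\in H^1_g$, as asserted in Theorem A.

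\begin{setup}\label{setup}
We now enlarge $F$ and pull back $X\to S$, $Y\to S$ and \eqref{eq:ext} along a dominant morphism of curves. We keep the same letters, and we leave $Y^\circ$, $A_p$ and $A_\dR$ unchanged. The classes $\nu$ considered below are pulled back from the original curve.

By semistable reduction \cite{KKMS}, we may assume that $X$ and $Y$ have projective semistable compactifications over the smooth completion $\overline S$ of $S$, and that the boundary of $Y$ has relative normal crossings over $S$. We may also assume that the \emph{cusps}, that is, the points of $\overline S\setminus S$, are rational. Fix a cusp $\infty$ and a point $b\in S(F)$. Put $r=\rk\cE$. We assume $r\geq2$, since otherwise no class has width two.
\end{setup}

Let $G$ be the differential Galois group of $\cE$ at $b$, with Lie algebra $\fg$. The kernel $U$ of its action on $\cH^\var_b$ is a $G$-stable subspace of $\Hom(A_\dR,\cH_b^\var)$. Let
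\[
\fu\subset\mathcal Hom(A_\dR\otimes\cO_S,\cH^\var)\subset\mathcal End(\cE)
\]
be the corresponding subconnection. It preserves every subconnection of a tensor construction on $\cE$.

\begin{lem}\label{lem:monodromy}
The group $G$ is connected, and $\fg=[\fg,\fg]$. Moreover, $\fu\cdot a_{\nu,\dR}=\cH_{\nu_\dR}$.
\end{lem}

\begin{proof}
The quotient $G/U$ is connected and semisimple, and its representation $U$ has no trivial constituent. This gives the first assertion. Let $a=a_{\nu,\dR}$, and let $\cW\subset\cH_K^\var$ be a subconnection. The class $\delta(a)$ dies modulo $\cW$ exactly when the corresponding subquotient of $\cE_K$ is semisimple. This happens exactly when $U$ acts trivially on that subquotient, that is, when $\fu\cdot a\subset\cW$. Now use Lemma~\ref{lem:boundary}.
\end{proof}

\begin{defn}
A vector $s\in\cE_x$ is \emph{transverse} if the image of $\fu_x\cdot s$ in $\cE_x/\Fil^0$ has dimension at least two.
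\end{defn}

This is a Zariski open condition, defined over $F$. If $\nu$ has width at least two, then every vector lifting $a_{\nu,\dR}$ is transverse, by Lemma~\ref{lem:monodromy}.

\subsection{Horizontal sections on residue discs}

Logarithmic de Rham cohomology extends $\cE$ and $\cH$ to vector bundles on $\overline S$, with logarithmic connections having nilpotent residues \cite{IKN05}. We extend $\Fil^0\cE$ to a subbundle. Spread everything out over a smooth model $\cS\subset\overline\cS$ in which the cusps are disjoint, so that the cohomology bundles are locally free and commute with base change.

For $p$ large, $\cE$ is then the value on $\overline\cS_{\cO_K}$ of a logarithmic crystal. It has a Frobenius $\Phi\colon\mathrm{Frob}^*\cE[1/p]\xrightarrow{\sim}\cE[1/p]$. By \cite[Proposition~2.24]{HK94}, there is an integer $c\geq1$, depending only on $\dim Y$ and $j$, such that
\begin{equation}\label{eq:c}
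p^c\Phi\ \text{ and }\ p^c\Phi^{-1}\ \text{ are integral.}
\end{equation}

For $\bar x\in\overline\cS(\overline{\mathbf F}_p)$, identify the completed local ring of $\overline\cS_W$ with $W[[t]]$. If $\bar x$ is the reduction of a cusp, take $t$ to vanish at the cusp. Put
\[
\Sol_{\bar x}(\cE)=(\cE\otimes\cR)^{\nabla=0}.
\]
This finite-dimensional $\bK$-vector space carries the semilinear bijection $\varphi=\Phi\circ\phi$. If $\bar x$ is rational over a finite unramified extension $L_0/K$, we take $t$ over $L_0$, and we write $\Sol_{\bar x,L_0}(\cE)$ for the sections with coefficients in $L_0$. A horizontal section is \emph{transverse} if its values at the points of $S$ in the disc are transverse.

\begin{prop}\label{prop:comparison}
Let $L/K$ be finite, with maximal unramified subfield $L_0$, and let $x\in S(L)$ reduce to $\bar x$. There is a $\varphi$-equivariant isomorphism
\[
D_\cris(\bE_x)\simeq\Sol_{\bar x,L_0}(\cE)
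\]
under which the map to $D_\dR(\bE_x)=\cE_x$ is evaluation at $x$. The same holds for $\bH_p$ and $\cH$.
\end{prop}

\begin{proof}
Let $\pi$ be a uniformizer of $L$. Let $\mathfrak S=\cO_{L_0}[[u]]\to\cO_L$ send $u$ to $\pi$, and let $\mathfrak S_{\mathrm{PD}}$ be the $p$-completed divided power envelope of the kernel, with the log structure given by $u$. Write $t(x)=\gamma(\pi)$ with $\gamma\in u\mathfrak S$. At a cusp, take $\gamma$ to be a power of $u$ times a unit. Then $t\mapsto\gamma$ extends $x$ to a morphism of log schemes $\Spf\mathfrak S_{\mathrm{PD}}\to\overline\cS$.

The compactification of $Y_x$ over $\cO_L$ is proper, log smooth and of Cartier type. By base change, its rational log crystalline cohomology over $\mathfrak S_{\mathrm{PD}}$ is $\gamma^*\cE[1/p]$. Its Hyodo--Kato cohomology $D_0$ is the fibre at $u=0$. The monodromy operator is a nonzero multiple of the residue of $\nabla$ at $t=0$; this residue is zero away from the cusps. The Hyodo--Kato map $D_0\to\cE_x$ is the unique $\varphi$-equivariant section $D_0\to\gamma^*\cE[1/p]$, followed by $u\mapsto\pi$ \cite[\S\S4--5]{HK94}. The semistable comparison theorem identifies $D_0$ and this map with $D_\st(\bE_x)\to D_\dR(\bE_x)$; see \cite{Bei13} and \cite[Proposition~3.18]{NN16}. Thus $D_\cris(\bE_x)$ is the kernel of the residue.

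By Dwork's trick, formal horizontal sections converge on the open disc. So evaluation at $t=0$ identifies $\Sol_{\bar x,L_0}(\cE)$ with the same kernel, compatibly with $\varphi$. The map $s\mapsto\gamma^*s$ also commutes with Frobenius, because a change of Frobenius lift is given by a Taylor isomorphism, and these preserve horizontal sections. A $\varphi$-equivariant lift of a $\varphi$-stable subspace of $D_0$ is unique: Frobenius contracts the kernel of $u\mapsto0$ faster than any geometric progression. Hence $s\mapsto\gamma^*s$ is the restriction of the Hyodo--Kato section. Its value at $u=\pi$ is $s(x)$.
\end{proof}

\begin{prop}\label{prop:section}
Suppose that $Z(\nu)$ meets the residue disc of $\bar x$. Then there is a $\varphi$-invariant $s\in\Sol_{\bar x}(\cE)$, defined over a finite unramified extension of $K$ and lifting $a_{\nu,\dR}$, such that $s(x)\in\Fil^0\cE_x$ for \emph{every} $x\in Z(\nu)$ in this disc.
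\end{prop}

\begin{proof}
For one point $x\in Z(\nu)$, Lemma~\ref{lem:boundary} gives an invariant vector of $\bE_x$ lifting $a_\nu$. It lies in $D_\cris(\bE_x)^{\varphi=1}\cap\Fil^0$. Proposition~\ref{prop:comparison} turns it into a $\varphi$-invariant section $s$ with $s(x)\in\Fil^0$. The image of $s$ in $A_\dR$ is constant. It equals $a_{\nu,\dR}$, by functoriality of the comparison for $Y^\circ\subset Y_x$.

It remains to see that $s$ does not depend on $x$. The difference of two such sections lies in $D_\cris(\bH^\var_{p,x})^{\varphi=1}$, computed over some finite extension $L$ of $K(x)$. So it suffices to show that $\Sol_{\bar x,L_0}(\cH)^{\varphi=1}=0$. Away from the cusps, the linearized Frobenius on this space is pure of weight $i-2j$ by \cite{KM74}. At a cusp, the space is the kernel of the local monodromy of a pure overconvergent $F$-isocrystal of weight $i-2j$ on a curve. Its weights are at most $i-2j$, by Crew's purity theorem for the monodromy filtration \cite[Theorem~10.8]{Cre98}. Since $i-2j<0$, the eigenvalue $1$ does not occur.
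\end{proof}

\section{The ramification bound}\label{sec:ram}

This section contains the main new argument.

\begin{thm}\label{thm:ram}
There is an integer $C$ with the following property. Let $p$ be large, and let $s\in\Sol_{\bar x}(\cE)$ be transverse and $\varphi$-invariant. If $x$ is a point of the residue disc, algebraic over $\bK$, with $s(x)\in\Fil^0\cE_x$, then $[\bK(x):\bK]\leq C$.
\end{thm}

The order of the choices matters. Everything in Subsection~\ref{ss:data} is defined over $F$, and is fixed before $p$, $\bar x$ and $s$.

\subsection{Auxiliary data over the number field}\label{ss:data}

Put
\[
D=2^{r+9}c,\qquad k=16cD,\qquad\cP=\bigoplus_{l\leq D}\Sym^l\cE^\vee.
\]
We view sections of $\cP$ as polynomial functions on $\cE$. Let $\cI\subset\cP$ be the subbundle of those vanishing on $\Fil^0\cE$. Let
\[
\cG\subset\cP\otimes_F\cP_b^\vee
\]
be the smallest subconnection on $\overline S$ whose fibre at $b$ contains the identity $\mathbf 1$ of $\cP_b$. That fibre is the span of the $G$-orbit of $\mathbf 1$, so $\cG$ stays minimal after extension of the constants. Each $m\in\cP_b$ gives a horizontal map $\cG\to\cP$, $\xi\mapsto\xi(m)$. Over $S$, its image is the smallest subconnection whose fibre at $b$ contains $m$.

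Fix a nonzero derivation $\partial$ of $F(S)/F$, and let it act on connections through $\nabla$. Fix an effective divisor $\Delta$ whose support contains the cusps and the zeros of $\partial$, and such that
\[
\partial\,\cP(n\infty+l\Delta)\subset\cP(n\infty+(l+1)\Delta)\qquad(n,l\geq0).
\]
Choose $n_0\geq0$ such that $H^1(\overline S,\cG\otimes\mathcal L)=H^1(\overline S,\cP\otimes\mathcal L)=0$ for all line bundles $\mathcal L$ of degree at least $n_0$. The degrees of the subsheaves of a fixed bundle are bounded above. So we can choose $d_0\geq0$ with $\deg(\cP/\cI)+\deg\cP'\leq d_0$ for every coherent subsheaf $\cP'$ of $\cP$, over any extension of $F$. Finally put
\[
C_0=d_0+(n_0+k\deg\Delta+1)\rk\cP,\qquad J=4kC_0,\qquad n=J+n_0.
\]

\begin{lem}\label{lem:cyclic}
There are sections $\xi_0,\dots,\xi_{J-1}\in H^0(\overline S,\cG(n\infty))$ such that $\xi=(\xi_l)_l$ generates the generic fibre of $\cG^{\oplus J}$ over the ring of differential operators $F(S)[\partial]$.
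\end{lem}

\begin{proof}
Let $z$ be a local parameter at $b$, and let $\widetilde{\mathbf 1}$ be the formal horizontal section of $\cG$ with value $\mathbf 1$ at $b$. Since $H^1(\cG(n\infty-Jb))=0$, we can choose
\[
\xi_l\equiv z^l\,\widetilde{\mathbf 1}\pmod{z^J}.
\]
Let $\cG'\subset\cG^{\oplus J}$ be the subconnection generated by $\xi$. For $l<J$, the value at $b$ of $(d/dz)^l\xi$ is $l!\,\mathbf 1$ in the $l$-th summand and zero in the others. The fibre functor at $b$ is exact. Hence the intersection of $\cG'$ with the $l$-th summand has $\mathbf 1$ in its fibre. By minimality, this intersection is the whole summand.
\end{proof}

\begin{lem}\label{lem:norms}
There is a constant $C_1$ such that the following holds for $p$ large, for every $\bar x$ and for every $\ep>0$. If $\iota_0,\dots,\iota_{J-1}\in\Sol_{\bar x}(\cG^\vee)$ and $\Psi=\sum_l\iota_l(\xi_l)$, then
\[
p^{-C_1\ep}\max_l|\iota_l|_\ep\leq|\Psi|_\ep\leq p^{C_1\ep}\max_l|\iota_l|_\ep.
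\]
\end{lem}

\begin{proof}
Let $h\in F(S)$ be fixed. For $p$ large, $h$ has no pole along the special fibre of $\overline\cS_W$. On any residue disc it is then an element of $W[[t]]$ divided by a distinguished polynomial of degree at most $\deg h$. Hence
\begin{equation}\label{eq:rational}
|h|_\ep\leq p^{\ep\deg h}.
\end{equation}
Take a finite open cover of $\overline S$ with bases of $\cG$ and of the tangent bundle. For $p$ large it spreads out to such a cover of $\overline\cS_W$. Applying \eqref{eq:rational} to the coordinates of the $\xi_l$ gives the upper bound. Applying it to the coordinates of $\partial$, together with \eqref{eq:gauss}, gives $|\partial h|_\ep\leq p^{O(\ep)}|h|_\ep$ for all $h\in\Frac\cR$.

Let $\beta$ be one of our finitely many basis vectors of $\cG$, and let $l<J$. By Lemma~\ref{lem:cyclic}, some operator $\mathcal D_{l,\beta}\in F(S)[\partial]$ sends $\xi_l$ to $\beta$ and kills $\xi_{l'}$ for $l'\neq l$. Since the $\iota_l$ are horizontal,
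\[
\iota_l(\beta)=\mathcal D_{l,\beta}\Psi.
\]
Applying \eqref{eq:rational} to the finitely many coefficients of these operators gives the lower bound.
\end{proof}

\subsection{Functions with many zeros}

Now let $p$ be large, and let $s$ be as in Theorem~\ref{thm:ram}. Extend the constants to $\bK$, and let $\eta$ be the generic point of $S_{\bK}$. Evaluation at $s$ is a horizontal ring homomorphism
\[
\iota\colon\Sym\cE_\eta^\vee\longrightarrow\Frac\cR.
\]
Let $\fp$ be its kernel, and let $\cN\subset\cP$ be the subconnection with generic fibre $\fp\cap\cP_\eta$. Put
\[
\cQ=\cP/(\cN+\cI),\qquad M=\cP_b/\cN_b,\qquad\mu=\dim M.
\]
The coherent sheaf $\cQ$ may have torsion.

\begin{lem}\label{lem:hilbert}
We have $4k\rk\cQ\leq\mu$. Also, $s$ does not lie identically in $\Fil^0\cE$.
\end{lem}

\begin{proof}
Let $a\in A_\dR\otimes\bK$ be the image of $s$. The ideal $\fp$ is a union of subconnections, so it is stable under the vector fields on $\cE_\eta$ defined by $\fu_\eta$. It contains the linear equations of the fibre over $a$. Modulo these equations, the vector field of $\omega\in\fu_\eta$ is the constant field $\omega\cdot a$. Hence $\fp$ is stable under differentiation in every direction belonging to $\fu_\eta\cdot a$.

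Since $s$ is transverse, there are $h_1,h_2\in\fu_\eta\cdot a$ that are independent modulo $\Fil^0$. Choose a basis $\lambda_1,\dots,\lambda_r$ of $\cE_\eta^\vee$ as follows: $\lambda_1,\lambda_2$ vanish on $\Fil^0$ and are dual to $h_1,h_2$, and $\lambda_3,\dots,\lambda_r$ vanish on $h_1,h_2$. Then $\fp$ is stable under $\partial/\partial\lambda_1$ and $\partial/\partial\lambda_2$. As the characteristic is zero, $\fp$ consists of the polynomials in $\lambda_1,\lambda_2$ whose coefficients lie in
\[
\fp'=\fp\cap\bK(S)[\lambda_3,\dots,\lambda_r].
\]
In particular $\lambda_1\notin\fp$, which is the second assertion.

Let $H(l)$ be the dimension, modulo $\fp'$, of the polynomials of degree at most $l$ in $\lambda_3,\dots,\lambda_r$. Then
\[
\rk\cQ\leq H(D),\qquad\mu\geq\binom{D/2+2}{2}H(D/2)\geq\frac{D^2}8H(D/2).
\]
For a graded monomial order, $H(l)$ counts the standard monomials of degree at most $l$. A divisor of a standard monomial is standard. Halving all exponents and rounding down is at most $2^r$-to-one, so $H(D)\leq2^rH(D/2)$. Therefore $\mu\geq2^{-r-3}D^2\rk\cQ=4k\rk\cQ$.
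\end{proof}

For $m\in\cP_b$, define $\iota_m\in\Sol_{\bar x}(\cG^\vee)$ by $\iota_m(\xi)=\iota(\xi(m))$. By the minimality of $\cG$, we have $\iota_m=0$ exactly when $m\in\cN_b$. Thus
\[
\|m\|_\ep=|\iota_m|_\ep
\]
is a norm on $M$. Give $M^J$ the maximum norm. For $\mathbf m=(m_l)\in M^J$, put
\[
\Psi_{\mathbf m}=\sum_l\iota_{m_l}(\xi_l)\in t^{-n}\cR.
\]

\begin{lem}\label{lem:siegel}
There is a subspace $M'\subset M^J$, of dimension at least $\mu J/2$, with the following property. For $\mathbf m\in M'$, the function $\Psi_{\mathbf m}$ vanishes to order at least $k$ at every point $x$ of the disc, outside $\Delta$, where $s(x)\in\Fil^0$.
\end{lem}

\begin{proof}
The bundle $\cN$ has a logarithmic connection with nilpotent residues, so it has degree zero. Hence
\[
\deg\cQ=\deg(\cP/\cI)+\deg(\cN\cap\cI)\leq d_0.
\]
The sheaf $\cQ(n\infty+k\Delta)$ is a quotient of $\cP(n\infty+k\Delta)$, so its $H^1$ vanishes. Riemann--Roch gives
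\[
h^0(\cQ(n\infty+k\Delta))\leq J\rk\cQ+C_0.
\]
For $\mathbf m\in M^J$, the section $P_{\mathbf m}=\sum_l\xi_l(m_l)$ of $\cP(n\infty)$ is well defined modulo $\cN$, and $\Psi_{\mathbf m}=\iota(P_{\mathbf m})$. Let $M'$ consist of those $\mathbf m$ for which
\[
P_{\mathbf m},\ \partial P_{\mathbf m},\ \dots,\ \partial^{k-1}P_{\mathbf m}
\]
map to zero in $H^0(\cQ(n\infty+k\Delta))$. By Lemma~\ref{lem:hilbert} and the choice of $J$, the codimension of $M'$ is at most
\[
k(J\rk\cQ+C_0)\leq\mu J/4+J/4\leq\mu J/2.
\]
Let $\mathbf m\in M'$ and $l<k$. Near $x$, the section $\partial^lP_{\mathbf m}$ is the sum of a section of $\cN$ and a section of $\cI$. So $\partial^l\Psi_{\mathbf m}$ vanishes at $x$. The lemma follows because $\partial$ is regular and nonzero at $x$.
\end{proof}

\subsection{The Frobenius estimate}

\begin{lem}\label{lem:frobenius}
On $M$, we have $\vol(\|\cdot\|_{\ep/p},\|\cdot\|_\ep)\leq3cD\mu$ for every $\ep>0$.
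\end{lem}

\begin{proof}
The fibre $\cP_b$ carries a Frobenius $\varphi$, and we regard it as a constant $F$-crystal. By \eqref{eq:c}, the Frobenius of $\cP\otimes\cP_b^\vee$ and its inverse become integral after multiplication by $p^{2cD}$.

For $p$ large, $\cG$ is a subconnection on $\overline\cS_W$, hence a subcrystal. We claim that it is stable under Frobenius after inverting $p$. Indeed, $\Phi(\mathrm{Frob}^*\cG[1/p])$ is a subconnection on the proper rigid curve attached to $\overline S_{\bK}$. It is algebraic by GAGA. Its fibre at $b$ contains $\varphi(\mathbf 1)=\mathbf 1$. So it contains $\cG$, and the two have the same rank. This proves the claim.

Consequently $\cG^\vee$ has a Frobenius $\Phi$ with $p^{2cD}\Phi$ integral. The section $\iota_m$ is the image of $\iota\otimes m$ under $\cP^\vee\otimes\cP_b\to\cG^\vee$. Since $\varphi(s)=s$, we get $\varphi(\iota_m)=\iota_{\varphi(m)}$. Thus $\varphi$ preserves $\cN_b$ and acts on $M$, and \eqref{eq:gauss} gives
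\[
\|\varphi(m)\|_{\ep/p}\leq p^{2cD}\|m\|_\ep.
\]
The map $p^{cD}\varphi^{-1}$ preserves a lattice in $M$, so $\log_p|\det\varphi|\geq-cD\mu$. Now apply (2) and (3) of Notation~\ref{notn:vol}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ram}]
Put $e=[\bK(x):\bK]$ and $\ep=1/e$. If $x$ lies in the support of $\Delta$, then $e\leq\deg\Delta$. Assume that it does not. The $e$ conjugates $x'$ of $x$ over $\bK$ lie in $|t|\leq p^{-\ep}$, and all of them satisfy $s(x')\in\Fil^0$.

For $\mathbf m\in M'$, the function $t^n\Psi_{\mathbf m}\in\cR$ therefore has at least $ke$ zeros in that closed disc. By \eqref{eq:schwarz},
\[
|\Psi_{\mathbf m}|_{\ep/p}\geq p^{k/2-n\ep}|\Psi_{\mathbf m}|_\ep.
\]
Put $C_2=n+2C_1$. Lemma~\ref{lem:norms} gives
\[
\|\mathbf m\|_{\ep/p}\geq p^{k/2-C_2\ep}\|\mathbf m\|_\ep\qquad(\mathbf m\in M').
\]
On all of $M^J$, and hence on $M^J/M'$, we have $\|\cdot\|_{\ep/p}\geq\|\cdot\|_\ep$. Suppose that $e>C_2$. Then $k/2-C_2\ep>8cD-1>6cD$. Since $\dim M'\geq\mu J/2$, the relative volume of the two norms on $M^J$ exceeds $3cD\mu J$. This contradicts Lemma~\ref{lem:frobenius}. So $e\leq\max(C_2,\deg\Delta)$, and this bound is independent of $p$, $\bar x$ and $s$.
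\end{proof}

\section{Finiteness of the set of residue discs}\label{sec:discs}

Let $\cT\to S$ be the $G$-torsor of frames $\cE_b\to\cE_x$ furnished by differential Galois theory. It carries a connection whose leaves are Zariski dense. Fix a nonconstant function $z\in\cO(S)$.

\begin{prop}\label{prop:dependence}
There is an integer $d_1$ with the following property. Let $\Lambda$ be a field with $2r$ derivations, whose common field of constants $\Lambda_0$ is algebraically closed and contains $F$. For $1\leq l\leq r$, suppose given
\begin{itemize}
\item a point $x_l\in S(\Lambda)\setminus S(\Lambda_0)$;
\item a horizontal frame $y_l\in\cT(\Lambda)$ above $x_l$;
\item a transverse vector $s_l\in\Fil^0\cE_{x_l}$.
\end{itemize}
Assume that the vectors $\zeta_l=y_l^{-1}s_l\in\cE_b\otimes\Lambda$ lie in one orbit of $\mathrm{GL}(\cE_b\otimes\Lambda_0)$. Then, for some $l<l'$, the elements $z(x_l)$ and $z(x_{l'})$ satisfy a nonzero polynomial relation over $\Lambda_0$ of degree at most $d_1$.
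\end{prop}

\begin{proof}
The $\zeta_l$ together generate a field of transcendence degree at most $r$ over $\Lambda_0$. The $x_l$ add at most $r$. The frame $y_l$ is a point of the scheme
\[
\{y\in\cT_{x_l}:y\zeta_l\in\Fil^0\},
\]
which is defined over $\Lambda_0(x_l,\zeta_l)$. Its tangent space at $y_l$ has dimension at most $\dim G-2$, because $s_l$ is transverse. Hence $\Lambda_0(y_1,\dots,y_r)$ has transcendence degree at most
\[
2r+r(\dim G-2)=r\dim G.
\]
By Theorem~\ref{thm:ax}, two of the $x_l$ are algebraically dependent.

Suppose that no uniform $d_1$ exists, and take a nonprincipal ultraproduct of counterexamples for $d_1=1,2,\dots$. The hypotheses are first-order, so they hold in the ultraproduct. We obtain a relation of some finite degree there. A relation of that degree then holds in infinitely many factors, which is a contradiction.
\end{proof}

\begin{thm}\label{thm:discs}
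Let $p$ be large. Consider the pairs $(x,s)$ in which $x\in S(\overline K)$, the section $s\in\Sol_{\bar x}(\cE)$ is transverse, $\varphi$-invariant and defined over a finite unramified extension of $K$, and $s(x)\in\Fil^0$. Only finitely many reductions $\bar x$ occur among these pairs.
\end{thm}

\begin{proof}
Take $p>\max(C!+1,d_1)$, and put $\varpi=p^{1/C!}$ and $K'=K(\varpi)$. By Theorem~\ref{thm:ram}, each $x$ is tamely ramified of index at most $C$. So it is rational over $K'^{\mathrm{ur}}$. Let $\sigma$ be the Frobenius of $K'^{\mathrm{ur}}/K'$, and let $\mathrm{Fr}$ be the $q$-power Frobenius of the special fibre of $\cS_{\cO_K}$.

The ideal $(\varpi)$ has divided powers. Let $x,x'$ be points of $\cS$ with values in a flat $p$-adic $\cO_{K'}$-algebra, such that $x'\equiv\mathrm{Fr}\circ x\pmod\varpi$. The $F$-crystal structure gives a functorial horizontal isomorphism
\[
\Phi(x,x')\colon x'^*\cE[1/p]\xrightarrow{\ \sim\ }x^*\cE[1/p].
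\]
On $\Sol_{\bar x}(\cE)$, the iterate of $\varphi$ corresponding to $\mathrm{Fr}$ is conjugation by $\sigma$ followed by this isomorphism. So each of our pairs with $\bar x\in\cS$ satisfies
\begin{equation}\label{eq:difference}
\Phi(x,\sigma x)\big(\sigma(s(x))\big)=s(x).
\end{equation}

Let $\Spf R$ be a nonempty affine open in the $p$-adic completion of $\cS_{\cO_{K'}}$, on which $z$ is \'etale and $\cE$ is free. It omits only finitely many residue discs. Put
\[
T^\circ=R\langle w_1,\dots,w_{r-1}\rangle,\qquad T=T^\circ[1/p].
\]
Let $x_1\in\cS(T^\circ)$ be the tautological point. Define $x_2,\dots,x_r$ by
\[
x_{l+1}\equiv\mathrm{Fr}\circ x_l\pmod\varpi,\qquad z(x_{l+1})=z(x_l)^q+\varpi w_l.
\]
The total space of $x_1^*\cE$ over $\Spec T$ is the Noetherian scheme $\mathbf A^r_T$, of dimension $2r$. Let $s_1$ be its tautological vector, and define $s_2,\dots,s_r$ by $\Phi(x_l,x_{l+1})s_{l+1}=s_l$. By \eqref{eq:difference}, each pair $(x,s)$ with $\bar x\in\Spf R$ gives a $\overline K$-point of $\mathbf A^r_T$ at which
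\[
x_l=\sigma^{l-1}x,\qquad s_l=\sigma^{l-1}(s(x)).
\]
At such a point every $s_l$ is transverse and lies in $\Fil^0$.

Suppose that there is an infinite sequence of pairs with distinct $\bar x$. Let $Z\subset\mathbf A^r_T$ be minimal among the reduced closed subschemes that contain infinitely many of the resulting points. Then $Z$ is integral, and these points are dense in it. At the generic point of $Z$, each $s_l$ is transverse and lies in $\Fil^0$. Moreover each $z(x_l)$ is transcendental over $K'$, because it takes infinitely many values.

Since $T$ is excellent and Jacobson, $Z$ has a regular closed point, and its residue field is finite over $K'$. Completing there, we embed $\cO(Z)$ over $K'$ in $\overline K[[t_1,\dots,t_{2r}]]$. Let $\Lambda$ be the fraction field of this ring, with the derivations $\partial/\partial t_l$. Its field of constants is $\overline K$. A formal horizontal section of $\cT$ at $x_l(0)$ gives a horizontal frame $y_l$ above $x_l$. Because $\Phi(x_l,x_{l+1})$ is horizontal, the matrices
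\[
y_l^{-1}\Phi(x_l,x_{l+1})\,y_{l+1}
\]
are constant. So Proposition~\ref{prop:dependence} applies. It gives $l<l'$ and a nonzero polynomial $P$ over $\overline K$, of degree less than $p$, with $P(z(x_l),z(x_{l'}))=0$.

The norm of $P$ to $K'$ gives a relation in $\cO(Z)$. So at each of our points of $Z$, one of the finitely many conjugates of $P$ vanishes. Scale that conjugate to have Gauss norm one, and let $\overline P$ be its reduction. Then $z(\bar x)^{q^{l-1}}$ is a root of
\[
\overline P\big(X,X^{q^{l'-l}}\big).
\]
This polynomial is nonzero, because $\deg\overline P<q$. Hence only finitely many $\bar x$ occur, a contradiction.
\end{proof}

\section{Bloch--Kato local conditions and specialization}\label{sec:global}

In the statements of this section, $S$ is again the curve of the introduction.

\subsection{The local theorem}

\begin{thm}\label{thm:local}
There is a constant $C$ such that the following hold for every large $p$ and every $v\mid p$, with $K=F_v$.
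\begin{enumerate}
\item If $\nu\in H^1(S_K,\bH_p)$ has width at least two, then every point of $Z(\nu)$ has ramification index at most $C$ over $K$.
\item There is an integer $B$ such that $\#Z(\nu)\leq B$ for all such $\nu$.
\end{enumerate}
\end{thm}

\begin{proof}
The curve of Set-up~\ref{setup} maps onto $S$ minus a fixed finite set, and its field of constants is unramified at large $p$. By Lemma~\ref{lem:width}(1), we may work on that curve. In each residue disc that meets $Z(\nu)$, Proposition~\ref{prop:section} provides a $\varphi$-invariant section $s$. It is transverse by Lemma~\ref{lem:monodromy}. So (1) follows from Theorem~\ref{thm:ram}.

By Theorem~\ref{thm:discs}, all the sets $Z(\nu)$ together meet only finitely many discs. Fix one of them, and put $\ep=1/C$. By (1), the zeros in this disc lie in $|t|\leq p^{-\ep}$. Fix a basis of the annihilator of $\Fil^0\cE$ over $W[[t]]$. Its pairings with $\Sol_{\bar x}(\cE)$ span a finite-dimensional subspace of $\cR$, independent of $\nu$. The norms $|\cdot|_\ep$ and $|\cdot|_{\ep/p}$ are equivalent on this subspace. Hence \eqref{eq:schwarz} bounds the number of zeros in $|t|\leq p^{-\ep}$ of all its nonzero elements. By Lemma~\ref{lem:hilbert}, one of the pairings with $s$ is nonzero. It vanishes on the part of $Z(\nu)$ in the disc. This proves (2).
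\end{proof}

\subsection{The global theorem}

We use the following result of Cadoret--Tamagawa \cite[Theorem~1.1]{CT13}. Let $\rho\colon\pi_1(S)\to\mathrm{GL}_r(\Z_p)$ be continuous, and assume that the Lie algebra of $\rho(\pi_1(S_{\overline F}))$ is perfect. Then, for each $B$, the decomposition group at $x$ has open image in $\rho(\pi_1(S))$ for all but finitely many closed points $x$ of degree at most $B$.

\begin{thm}\label{thm:global}
Let $p$ be large, let $v\mid p$, and let $B$ be as in Theorem~\ref{thm:local}. There is a finite set $\Sigma$ of closed points of $S$ such that the following hold for every $\nu\in H^1(S,\bH_p)$ whose restriction to $S_{F_v}$ has width at least two.
\begin{enumerate}
\item We have $\sum[F(x)_w:F_v]\leq B$, where the sum runs over all closed points $x$ and all places $w\mid v$ of $F(x)$ with $\loc_w\nu(x)=0$.
\item We have $\nu(x)\neq0$ for every $x\notin\Sigma$.
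\end{enumerate}
\end{thm}

\begin{proof}
A pair $(x,w)$ as in (1) gives $[F(x)_w:F_v]$ points of $Z(\nu)$, and different pairs give different points. This proves (1). In particular, $\nu(x)=0$ forces $[F(x):F]\leq B$.

For (2), pass to Set-up~\ref{setup}; the degrees remain bounded. Let $\mathfrak l$ be the $p$-adic Lie algebra of the geometric monodromy of $\bE$. The Zariski closure of this monodromy group becomes isomorphic to $G$ over $\C$. So it is connected, and the algebraic hull of $\mathfrak l$ is perfect. A linear Lie algebra and its algebraic hull have the same derived algebra. Hence $\mathfrak l$ is perfect.

By \cite{CT13}, outside a finite set independent of $\nu$, the decomposition group at a point $x$ of bounded degree has open image. Suppose that $\nu(x)=0$ at such a point. By Lemma~\ref{lem:boundary}, $a_\nu$ has a lift fixed by an open subgroup of the geometric monodromy. By connectedness, the lift is fixed by all of it. Thus $\bar\nu^\var=0$. Then $\bar\nu$ lies in the image of the cup product $H^1(S)\otimes H^i(X)\to H^{i+1}(X)$, and so does $\nu_\dR$. This means that $\nu$ has width zero, a contradiction.
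\end{proof}

\begin{proof}[Proof of Theorem A]
By Lemma~\ref{lem:width}(2), Theorem~\ref{thm:global} applies to every nonzero class in $H^1(S,\bV_p)$, at every $v\mid p$. Its second assertion gives (1). Its first assertion gives (2) for $[F(x):F]>B$. Applied to each of the finitely many $v\mid p$, it also gives (3).
\end{proof}

\subsection{Examples}

\begin{eg}[Abelian schemes]
Let $\mathcal A\to S$ be an abelian scheme without isotrivial part. The Kummer class of a section $P$ has width equal to the relative dimension of the smallest abelian subscheme containing a multiple of $P$. This follows from Manin's kernel theorem, in the form given in \cite{And92}. So Theorem~\ref{thm:global}(2) recovers the finiteness theorems of \cite{MZ20,BC20} for such $\mathcal A$.

Suppose in addition that the relative dimension is at least two and that the monodromy is absolutely irreducible. Theorem A(2) then gives a Leopoldt-type statement. For $p$ large and every $x$ of large degree, the closure of $\mathcal A(S)$ in $\prod_{w\mid p}\mathcal A_x(F(x)_w)$ has dimension equal to the rank of $\mathcal A(S)$.
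\end{eg}

\begin{eg}[Eisenstein classes]
Let $N\geq3$ and $m\geq1$. Take $S=Y(N)$ over $\Q(\mu_N)$, with universal elliptic curve $E$, and put $\bV_p=(\Sym^mV_pE)(1)$. The connection $\cV$ is irreducible of rank $m+1$, and $\Fil^0\cV=0$. So $\cV$ is wide. Beilinson's Eisenstein classes span a subspace of $H^1(S,\bV_p)$ whose dimension is the number $c_N$ of cusps \cite{Bei86}. Hence, for $p$ large,
\[
\dim H^1_g\big(F(x),(\Sym^mV_pE_x)(1)\big)\geq c_N
\]
for all but finitely many elliptic curves over $\overline\Q$ with level $N$ structure. When $x$ has large degree, the $p$-adic regulators of the Eisenstein classes at $x$ also span a space of dimension $c_N$.
\end{eg}

\begin{eg}[Ceresa classes]
Consider a family of curves of genus $g\geq3$ over $S$ whose monodromy has finite index in the mapping class group. Let $\bV_p$ be the primitive part of $R^{2g-3}f_*\Q_p(g-1)$ for the relative Jacobian. It is absolutely irreducible, of weight $-1$ and of rank at least $14$. So $\cV$ is wide. The Ceresa class in $H^1(S,\bV_p)$ is nonzero, because it is given by the Johnson homomorphism; see \cite{HM05}. Let $p$ be large. By Theorem A(3), for all but finitely many members of the family over $\overline\Q$, the $p$-adic Ceresa class is nonzero at every place above $p$.
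\end{eg}

\appendix
\section{An Ax--Schanuel inequality}\label{app}

The following is a special case of the theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}. We need it over abstract differential fields, so we include their argument, which extends that of Ax \cite{Ax71}. Recall that $G$ is connected and that $\fg$ is perfect.

\begin{thm}\label{thm:ax}
Let $\Lambda$ be a field with a family of derivations, whose common field of constants $\Lambda_0\supset F$ is algebraically closed. Let $r\geq2$, and let $y_1,\dots,y_r\in\cT(\Lambda)$ be horizontal, with nonconstant images $x_l\in S(\Lambda)$. If $\Lambda_0(y_1,\dots,y_r)$ has transcendence degree at most $r\dim G$, then two of the $x_l$ are algebraically dependent over $\Lambda_0$.
\end{thm}

\begin{proof}
Extend the constants to $\Lambda_0$. Let $\theta$ be the $\fg$-valued connection form on $\cT$, and put $\Theta=(y_l^*\theta)_l\in\Omega_{\Lambda/\Lambda_0}\otimes\fg^r$. It satisfies $d\Theta=-\frac12[\Theta,\Theta]$, and it vanishes on the given derivations. View it as a $\Lambda$-linear map
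\[
(\fg^r)^\vee\otimes\Lambda\longrightarrow\Omega_{\Lambda/\Lambda_0}.
\]
The image lies in the span of the differentials of elements of $\Lambda_0(y_1,\dots,y_r)$, and it does not contain $dz(x_1)$. By the hypothesis on the transcendence degree, the kernel is nonzero.

By Cartan's formula, the Lie derivatives of $\Theta$ along the given derivations vanish. So the kernel is stable under these derivations, and is therefore defined over $\Lambda_0$. Write it as $\fh^\perp\otimes\Lambda$, with $\fh\subsetneq\fg^r$. Then $\Theta$ maps $\mathrm{Der}_{\Lambda_0}(\Lambda)$ onto $\fh\otimes\Lambda$. The formula for $d\Theta$ shows that $\fh$ is a Lie subalgebra.

Suppose that $\fh$ surjects onto every pair of factors. For $2\leq l\leq r$, choose an element of $\fh$ with prescribed first coordinate and with $l$-th coordinate zero. The iterated bracket of these elements is supported on the first factor. Since $\fg$ is perfect, such brackets span that factor. The same holds for every factor, which contradicts $\fh\neq\fg^r$. So the projection $\fh'$ of $\fh$ to some pair $(l,l')$ is a proper subalgebra of $\fg^2$. Its algebraic hull $\fh''$ has the same derived algebra, so it is proper too. Let $H''\subset G^2$ be the connected subgroup with Lie algebra $\fh''$.

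Let $V'\subset\cT^2$ be the Zariski closure of $(y_l,y_{l'})$ over $\Lambda_0$, and let $V''$ be the closure of $V'\cdot H''$. On the smooth locus of $V''$, the connection form takes values in $\fh''$. In particular $V''\neq\cT^2$.

Assume that $x_l$ and $x_{l'}$ are algebraically independent. At a general point, the tangent space of $V''$ then surjects onto that of $S^2$. It also contains the vertical vectors given by $\fh''$. Subtracting vertical parts, we see that it contains the whole horizontal subspace. So $V''$ contains a formal leaf of $\cT^2$. Such a leaf is a product of two Zariski dense leaves, hence is Zariski dense. This is a contradiction.
\end{proof}

\end{document}
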